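\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
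\newcommand{\tL}{\tilde L}
\newcommand{\msc}{m_{\rm sc}}
\newcommand{\del}{\partial}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1 (#2).}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Edge Universality of Random Matrices\\ with a Sparse Variance Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric $N\times N$ matrices with independent entries of size at most $1/q$, whose variances form an arbitrary doubly stochastic matrix with spectral gap $\gamma$. For $\gamma\ge N^\varepsilon q^{-2/3}$ we prove that
(i) the extreme eigenvalues are optimally rigid around an explicit random edge;
(ii) their fluctuations around this edge follow the Tracy--Widom law.
The exponent $2/3$ cannot be improved. The result covers random weights on any expander of degree $N^\varepsilon$. A refinement covers band matrices on $(\mathbb Z/L\mathbb Z)^d$, $d\ge3$, of width $W\ge L^{4/(d+4)+\varepsilon}$, which for $d\ge9$ goes below the previous barrier $W=L^{1/3}$.
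\end{abstract}

\section{Introduction}

This paper concerns the extreme eigenvalues of random matrices that are both sparse and inhomogeneous. The basic example is obtained by fixing an $M$-regular graph on $N$ vertices and placing independent centered weights of variance $1/M$ on its edges. The complete graph gives a Wigner matrix. The graph that joins points of $(\mathbb Z/L\mathbb Z)^d$ at distance at most $W$ gives a random band matrix, with $N=L^d$ and $M\asymp W^d$. More generally, the variances of the entries may form any doubly stochastic matrix $S$, called the variance profile, and $1/M$ is then the largest variance.

The semicircle law holds for all such matrices when $M$ grows, even on mesoscopic scales \cite{EKYY1}. The extreme eigenvalues are more sensitive to $S$. Their Tracy--Widom law was proved for Wigner matrices in \cite{Sos}, and for variances comparable to $1/N$ in \cite{BEY}. Sodin treated random signs on random regular graphs with $M\gg N^{2/3}$ \cite{So1}, and one-dimensional band matrices with $W\gg L^{5/6}$ \cite{So2}, and he asked about higher dimensions. For unimodular entries, Liu and Zou \cite{LZ1} identified $L^{(1-d/6)_+}$ as the critical width. They proved edge universality above it for $d<4$, and for $W\ge L^{1/3+\varepsilon}$ when $d\ge4$. Rigidity and delocalization at the edge for $d\le 2$ are proved in \cite{YY}. For general profiles and symmetrically distributed entries, edge universality was proved in \cite{LZ2} under a mixing condition that forces $M\gg N^{2/3}$; see \cite{LZ3} for comparison theorems between profiles.

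The universality theorems of \cite{Sos,BEY,So1,So2,LZ1,LZ2} all require $M\gg N^{1/3}$, and there is a reason for this. The sum of the squares of the entries is expected to move the edge by a random amount of order $(NM)^{-1/2}$, which exceeds the Tracy--Widom scale $N^{-2/3}$ when $M\ll N^{1/3}$. For sparse matrices of Erd\H os--R\'enyi type, where all variances equal $1/N$ and the mean degree plays the role of $M$, this effect was established in \cite{HLY,HK}. Building on \cite{LS,HLY,Lee}, Huang and Yau \cite{HY} showed that in that model the Tracy--Widom law is only hidden: it reappears, down to degree $N^\varepsilon$, once the eigenvalues are measured from a random edge (see \cite{HHW} for the noncentered case). This leaves the following question. \emph{Does the Tracy--Widom law survive for $M\ll N^{1/3}$ when the geometry of the matrix is prescribed, and how well connected must the profile be?}

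We show that it survives, around a random edge, whenever the spectral gap of $S$ is at least $N^\varepsilon M^{-1/3}$, and that it can fail when the gap is $N^{-\varepsilon}M^{-1/3}$. No condition on short cycles and no symmetry of the entries is needed. In particular, the gaps between the largest eigenvalues converge to the gaps of the Airy$_1$ point process.

The key idea comes from \cite{HY} and its predecessors \cite{HLY,Lee}. The Stieltjes transform $m(z)$ satisfies a self-consistent equation with \emph{random} coefficients to optimal precision, and this equation locates the edge. We also follow the three steps of \cite{HY}: rigidity, universality after adding a small Gaussian component \cite{LY}, and removal of that component. In \cite{HY} the coefficients are sums over weighted forests, and the motion of the edge is matched term by term with a cumulant expansion. For a general profile the expansion contains arbitrary subgraphs and long-range propagators, so we construct the equation in another way.

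We read the coefficients off the sample, by interpolating $z$ as a function of $m$ at finitely many points far from the spectrum. The equation then says that a high order divided difference of $z$ with respect to $m$ is small. To prove this, we run the proof of the local law in an algebra of functions whose norm measures divided differences. The ingredients are versions of the $T$-equation \cite{EKYY2}, fluctuation averaging \cite{EKY} and graphical expansions \cite{YYY}. For the comparison step we use a test function that is invariant under translations of the spectrum. The term that would move the edge then becomes a total derivative, and it never has to be computed.

Two limitations should be stated. Our condition is optimal among conditions on the gap and the size of the entries, but we do not expect the resulting exponent $4/(d+4)$ for band matrices to be optimal. The range $W\ge L^\varepsilon$ in a fixed large dimension remains open. Also, the graph here is fixed and the weights are random, so our results are separate from those for unweighted random regular graphs \cite{HMY}.

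\medskip\noindent\textbf{Organization.} The rest of this section gives the model and the results. Section~\ref{s:rig} constructs the random edge and proves rigidity. Section~\ref{s:dbm} treats matrices with a small Gaussian component, and Section~\ref{s:comp} removes that component. Section~\ref{s:ex} contains the examples.

\medskip\noindent\textbf{Notations.} We write $A\lesssim B$ for $|A|\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants may depend on $\varepsilon$ and on the moment bounds below. The letter $\tau$ denotes an arbitrarily small fixed exponent, and $z=E+\ri\eta$. We put $\langle A\rangle=N^{-1}\Tr A$, $J_{xy}=1/N$ and $\Pi=I-J$. An entry is an unordered pair $e=\{x,y\}$; we write $\del_e=\del_{xy}$ for the derivative in $h_{xy}=h_{yx}$, and $\kappa_p(e)$ for the $p$-th cumulant of $h_e$. The GOE has variances $(1+\delta_{xy})/N$.

\subsection{Random matrices with a variance profile}

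\begin{definition}\label{d:model}
Let $H=(h_{xy})$ be a real symmetric $N\times N$ matrix whose entries with $x\le y$ are independent and centered. We assume that $s_{xy}=\E h_{xy}^2$ satisfies $\sum_ys_{xy}=1$, and that for some $q=q(N)$ and constants $C_p$,
\[
s_{xy}\le q^{-2},\qquad \E|h_{xy}|^p\le C_p\,s_{xy}\,q^{2-p}\quad(p\ge3).
\]
With $S=(s_{xy})$, let $\gamma\in(0,1/2]$ be such that $\|S\Pi\|\le1-\gamma$, and put
\[
\fg=\max_x\sum_{n\ge1}\Big((S^{2n})_{xx}-\frac1N\Big).
\]
\end{definition}

Thus $\gamma$ is a lower bound for the two-sided spectral gap, and $\fg$ measures the excess returns of the random walk $S$. The definition includes weighted $M$-regular graphs, with $q^2=M$, and the sparse matrices of \cite{HY}. We denote the eigenvalues of $H$ by $\lambda_1\ge\dots\ge\lambda_N$, and put $G(z)=(H-z)^{-1}$ and $m(z)=\langle G(z)\rangle$. The Stieltjes transform of the semicircle law is $\msc$.

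\begin{definition}
An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-C})$ for every $C$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le N^\tau B$ w.o.p.\ for every $\tau>0$. A bound holds \emph{on} an event $\Omega$ if it holds for $\mathbf 1_\Omega A$.
\end{definition}

All such bounds are uniform in the indices and parameters. By Lipschitz continuity and a union bound, they hold simultaneously for all spectral parameters considered.

\subsection{Main Results}

We assume that for some fixed $\varepsilon>0$,
\begin{equation}\label{e:gap}
\gamma\ge N^\varepsilon\big(q^{-1}+\fg^{1/2}+N^{-1/3}\big).
\end{equation}
Since $(S^{2n}\Pi)_{xx}\le(1-\gamma)^{2n-2}q^{-2}$, we have $\fg\le q^{-2}/\gamma$. Also $q\le N^{1/2}$. Hence \eqref{e:gap} follows, with a smaller $\varepsilon$, from the simpler condition
\begin{equation}\label{e:gap2}
\gamma\ge N^\varepsilon q^{-2/3}.
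\end{equation}
The random edge $\tL$ is given in Definition~\ref{d:edge}. It is an explicit algebraic function of the values of $m$ at boundedly many deterministic points, whose distance from the real axis is much larger than $N^{-2/3}$.

\begin{theorem}\label{t:rig}
Let $H$ be as in Definition~\ref{d:model} and assume \eqref{e:gap}. Then $|\lambda_k-\tL|\prec N^{-2/3}$ for every fixed $k$.
\end{theorem}

\begin{theorem}\label{t:TW}
Let $H$ be as in Definition~\ref{d:model} and assume \eqref{e:gap}. For every fixed $k$,
\[
N^{2/3}\big(\lambda_1-\tL,\dots,\lambda_k-\tL\big)\ \Longrightarrow\ (\mathsf a_1,\dots,\mathsf a_k),
\]
where $\mathsf a_1>\mathsf a_2>\cdots$ is the Airy$_1$ point process, the edge limit of the GOE.
\end{theorem}

Replacing $H$ by $-H$ gives the corresponding statements for the smallest eigenvalues.

\begin{corollary}\label{c:ex}
Let $h_{xy}=\sqrt{s_{xy}}\,a_{xy}$, where the $a_{xy}$, $x\le y$, are independent and centered, with variance one and uniformly bounded moments of each order. Theorems~\ref{t:rig} and~\ref{t:TW} hold in the following cases.
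\begin{enumerate}
\item[(i)] $S$ is the transition matrix of any $M$-regular graph with two-sided spectral gap at least $N^\varepsilon M^{-1/3}$.
\item[(ii)] $s_{xy}=(2W+1)^{-d}\,\mathbf 1(|x-y|_\infty\le W)$ on $(\mathbb Z/L\mathbb Z)^d$, where $d\ge3$ and $L^{4/(d+4)+\varepsilon}\le W<L/2$.
\end{enumerate}
\end{corollary}

The next result shows that the exponent $2/3$ in \eqref{e:gap2} is optimal.

\begin{proposition}\label{p:sharp}
Fix $a\in(0,1/6]$ and $\varepsilon>0$. There are Gaussian matrices as in Definition~\ref{d:model}, with $q\asymp N^a$ and $\gamma\asymp N^{-\varepsilon}q^{-2/3}$, for which $N^{2/3}(\lambda_1-\lambda_2)$ is not tight.
\end{proposition}

\section{Optimal Rigidity Estimates}\label{s:rig}

We fix the parameters
\[
\fc=\frac\varepsilon{20},\quad\theta=N^{-\fc},\quad\alpha=q^{-1}+\fg^{1/2}+N^{-1/3+10\fc},\quad\Lambda=\frac\alpha\theta,\quad\varrho=\theta^2\gamma,\quad D=\Big\lceil\frac{100}\fc\Big\rceil.
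\]
By \eqref{e:gap}, $N^{-1/3+10\fc}\le\alpha\le\theta^{10}\gamma$, and so $\Lambda\le\theta^7\varrho$. Besides these relations and the stochasticity of $S$, this section uses only
\begin{equation}\label{e:standing}
s_{xy}+\fg\lesssim\alpha^2,\qquad\E|h_{xy}|^p\lesssim s_{xy}\alpha^{p-2},\qquad\|S\Pi\|\le1-\gamma.
\end{equation}
In particular $h_e\prec\alpha$ and $\kappa_p(e)\lesssim s_e\alpha^{p-2}$.

\subsection{Local law}

Define
\[
\cD=\{z:\ |E|\le20,\ 0<\eta\le20,\ N\alpha^2\eta\ge\Im\msc(z)+\Lambda\}.
\]
Since $\Im\msc(z)/\eta$ decreases in $\eta$, this set contains the vertical segment from each of its points up to $\eta=20$. It also contains every $z$ in this box with $\eta\ge N^{-2/3-8\fc}$ and $\Im\msc(z)\le\Lambda/(2\theta)$. The following law is proved in Section~\ref{s:entry}.

\begin{proposition}\label{p:weak}
Uniformly for $z\in\cD$,
\[
G_{xy}-\delta_{xy}m\prec\theta^{1/2}\Lambda,\qquad1+zm+m^2\prec\Lambda^2,\qquad m-\msc\prec\Lambda.
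\]
\end{proposition}

We will use the Ward identity $\sum_x|G_{xy}|^2=\Im G_{yy}/\eta$. For the resolvent $G^{(x)}$ of $H$ with row and column $x$ removed, and $y\ne x$, we have the Schur formulas
\begin{equation}\label{e:schur}
\begin{gathered}
G^{(x)}_{kl}=G_{kl}-\frac{G_{kx}G_{xl}}{G_{xx}},\qquad G_{xy}=-G_{xx}\sum_{k\ne x}h_{xk}G^{(x)}_{ky},\\
-\frac1{G_{xx}}=z-h_{xx}+\sum_{k,l\ne x}h_{xk}G^{(x)}_{kl}h_{lx}.
\end{gathered}
\end{equation}
For coefficients independent of row $x$, Rosenthal's inequality (applied twice after decoupling for the last bound) gives
\begin{equation}\label{e:lde}
\begin{gathered}
\sum_kh_{xk}b_k\prec\Big(\sum_ks_{xk}|b_k|^2\Big)^{1/2}+\alpha\max_k|b_k|,\\
\sum_k(h_{xk}^2-s_{xk})b_k\prec\alpha\max_k|b_k|,\qquad\sum_{k\ne l}h_{xk}b_{kl}h_{lx}\prec\max_{k\ne l}|b_{kl}|.
\end{gathered}
\end{equation}

\subsection{Higher order self-consistent equation}

Fix a large even integer $K=K(\varepsilon)$ and a \emph{center} $m_0\in[-1,-1/10]$. The \emph{reference points} are
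\[
z_j=-w_j-1/w_j,\qquad w_j=m_0+\varrho(1+\ri j),\qquad j=\pm1,\dots,\pm K/2.
\]
We have $\msc(z_j)=w_j$ and $|\Im z_j|\gtrsim\varrho^2$, and $z_j$ or $\bar z_j$ lies in $\cD$. By Proposition~\ref{p:weak}, $m(z_j)=w_j+O_\prec(\Lambda)$, so these values are well separated on the scale $\varrho$.

For a function $f$ with $f(\bar z)=\overline{f(z)}$, let $A_f$ be the polynomial of degree less than $K$ with $A_f(m(z_j))=f(z_j)$ for all $j$. Put
\[
f^\circ(z)=f(z)-A_f(m(z)).
\]
The polynomial $A_f$ has real coefficients, and Lagrange's formula gives, w.o.p.,
\begin{equation}\label{e:lagr}
|A_f^{(n)}(u)|\lesssim\varrho^{-n}\max_j|f(z_j)|\qquad\text{for }|u-m_0|\le3\varrho.
\end{equation}
Let $Q=A_f$ for $f=z+m+1/m$, and define
\[
\Xi(u)=-u-1/u+Q(u).
\]
Then $Q^{(n)}\prec\Lambda^2\varrho^{-n}$ on this disc. For $m_0=-1$ it follows that $\Xi''=2+O(\theta)$ there, and that $\Xi'(-1)\prec\Lambda^2/\varrho$.

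\begin{definition}[Random edge]\label{d:edge}
Take $m_0=-1$. W.o.p.\ the function $\Xi$ has a unique critical point $m_c$ with $|m_c+1|\le\varrho$, and $m_c$ is real. We set $\tL=\Xi(m_c)$, and $\tL=2$ on the exceptional event.
\end{definition}

The bounds above give $\tL-2\prec\Lambda^2$. Put $\cD(m_0)=\{z\in\cD:|\msc(z)-m_0|\le\varrho/2\}$ and
\[
\Psi(z)^2=\frac{\Im m(z)}{N\eta}+\frac1{(N\eta)^2}+\frac1{N\varrho},\qquad\cL(z)=\Tr\log(H-z).
\]
Note that $\Psi\prec\alpha$ on $\cD$. Part (ii) of the next proposition is the random self-consistent equation. Parts (i) and (iii) are needed for the comparison.

\begin{proposition}\label{p:main}
If $K$ is large enough, the following hold uniformly for $z,z'\in\cD(m_0)$.
\begin{enumerate}
\item[(i)] $G^\circ_{xy}(z)\prec\Psi(z)$, and
\[
\sum_x(S\Pi)_{yx}\,G^\circ_{xy}(z)\,G^\circ_{xy}(z')\prec\theta\big(\Psi(z)+\Psi(z')\big)^2.
\]
The same bound holds with the last factor conjugated.
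\item[(ii)] $z=\Xi(m(z))+O_\prec(\Psi(z)^2)$.
\item[(iii)] Let $c_2(e)=s_e-1/N$, let $c_p(e)\lesssim s_e\alpha^{p-2}$ be real and deterministic for $p\ge3$, and put $V(z)=N^{-1}\sum_e\sum_{p=2}^{D+1}c_p(e)\del_e^p\cL(z)$. Then $V(z_j)\prec\Lambda^2$ and $V^\circ(z)\prec\theta\Psi(z)^2$.
\end{enumerate}
\end{proposition}

\subsection{Divided differences and cumulant expansion}

A \emph{configuration} consists of a center $m_0\in\mathbb C$ with $1/100\le|m_0|\le1$ and boundedly many pairs $(z_j,\mu_j)$, all deterministic. We require that $z_j$ or $\bar z_j$ lies in $\cD$ and that $|\mu_j-m_0|\lesssim\varrho$. We regard $z,\mu,m$ and $G_{xy}$ as functions of $j$. In the end a union bound will let us take $\mu_j=m(z_j)$; until then $\mu$ is not affected by derivatives in $H$.

For a set $I$ of $n+1$ indices whose $\mu_j$ are at mutual distance at least $\varrho/2$, put
\[
\Delta_If=\varrho^n\sum_{i\in I}\frac{f_i}{\prod_{j\in I\setminus\{i\}}(\mu_i-\mu_j)},\qquad[f]_n=\max_{|I|=n+1}|\Delta_If|.
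\]
The maximum is over such sets, and an empty maximum is zero. Thus $[f]_0=\max_j|f_j|$. By the definition and the Leibniz rule for divided differences,
\begin{equation}\label{e:leib}
[f]_n\lesssim[f]_0,\qquad[fg]_n\le\sum_{i=0}^n[f]_i\,[g]_{n-i}.
\end{equation}
If $I$ consists of the reference points and a point $z\in\cD(m_0)$, and $\mu=m$, then Newton's formula gives
\begin{equation}\label{e:newton}
f^\circ(z)=c\,\Delta_If,\qquad|c|\lesssim1,
\end{equation}
where $c$ does not depend on $f$.

We use the normalized variables
\[
Y=\frac{G-\mu}\Lambda,\qquad\by=(Y_{xx})_x,\qquad\zeta=\frac{\mu-m_0}{\theta\gamma}.
\]
Then $[\zeta]_0,[\zeta]_1\lesssim\theta$, and $[\zeta]_n=0$ for $n\ge2$.

Call a deterministic matrix $b$ \emph{admissible} if $b_{xk}\prec\alpha^2$ and the row and column sums of $|b_{xk}|$ are $O_\prec(1)$. Examples are $S$, $J$ and $\kappa_{p+1}(xk)/\alpha^{p-1}$. For $|t|\le1$ let $\Theta_t=(1-tS)^{-1}\Pi$, so that $S\Theta_t=\sum_{n\ge1}t^{n-1}S^n\Pi$. The absolute row sums of $S^n\Pi$ are at most $\min(2,\sqrt N(1-\gamma)^n)$. Moreover $\sum_{n\ge2}|(S^n\Pi)_{xk}|\le2\fg$, by the spectral theorem and Cauchy--Schwarz. Hence
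\begin{equation}\label{e:theta}
\gamma S\Theta_t\ \text{is admissible},\qquad(S\Theta_t)_{xk}\lesssim\alpha^2,\qquad S\Theta_t(1-tS)=S\Pi.
\end{equation}

A \emph{local polynomial} in some indices is an expression built from $\zeta$, from entries of $Y$ in these indices, and from deterministic $O_\prec(1)$ functions of the indices. The allowed operations are finitely many sums, products, and summations $\sum_kb_{xk}(\cdots)$ over one index $k$ with admissible $b$. The symbol $\cO$ denotes any local polynomial, and $\cP$ is the set of averages $N^{-1}\sum_x\cO(x)$. For example, $G_{xy}=\delta_{xy}\mu+\Lambda Y_{xy}$ is local. Since $b_{xu}\prec\Lambda^2$, this decomposition gives the following rule for indices $u,v$ other than the summation variable:
\begin{equation}\label{e:rule}
\sum_kb_{xk}G_{ku}\,\cO=\Lambda\cO,\qquad\sum_kb_{xk}G_{ku}G_{kv}\,\cO=\Lambda^2\cO.
\end{equation}

For a smooth function $F$ of $H$ define
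\[
\cS_e(F)=h_eF-\sum_{p=1}^D\frac{\kappa_{p+1}(e)}{p!}\del_e^pF,\qquad Z_{xy}=\sum_k\cS_{xk}(G_{ky}).
\]

\begin{lemma}\label{l:id}
We have $1+zm+m^2\in\langle Z\rangle+\Lambda^2\cP$, and
\begin{equation}\label{e:id}
G_{xy}-\delta_{xy}m=\delta_{xy}\mu^2\Lambda(S\Pi\by)_x+\langle Z\rangle G_{xy}-mZ_{xy}+\Lambda^2\cO.
\end{equation}
\end{lemma}

\begin{proof}
Start from $\delta_{xy}+zG_{xy}=\sum_kh_{xk}G_{ky}$, and use
\[
\del_{xk}G_{uv}=-(G_{ux}G_{kv}+G_{uk}G_{xv})/(1+\delta_{xk}).
\]
By \eqref{e:rule}, the terms with $p=1$ sum to $-G_{xy}\sum_ks_{xk}G_{kk}+\Lambda^2\cO$. Each monomial of $\del_{xk}^2G_{ky}$ contains $k$ three times, and hence contains a factor $G_{kx}$ or $G_{ky}$. So $p=2$ contributes $\alpha\Lambda\cO$. The terms with $p\ge3$ contribute $\alpha^2\cO$. As $\sum_ks_{xk}G_{kk}=m+\Lambda(S\Pi\by)_x$, we get
\[
\delta_{xy}+(z+m)G_{xy}+\delta_{xy}\mu\Lambda(S\Pi\by)_x=Z_{xy}+\Lambda^2\cO.
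\]
Averaging the diagonal gives the first claim. Multiplying by $m=\mu+\Lambda\cO$ and using the first claim gives the second.
\end{proof}

The next lemma controls sums of the centered terms $\cS_e$. Let $H'$ be an independent copy of $H$ and put $\sigma_e=h_e^2+h_e'^2$. By \eqref{e:lde}, $\sigma_e\prec\alpha^2$ and $\sum_k\sigma_{xk}\prec1$. Call $F$ \emph{tame} if, for each fixed $n\ge0$, its derivatives of order $n$ are $O(N^{20}(\theta^{1/2}/\alpha)^n)$ everywhere.

\begin{lemma}\label{l:meyer}
Let $\cE$ be a set of entries, let the $F_e$ be tame, and let $B\ge N^{-10}$ be deterministic. Suppose that for $0\le a,b\le2D$,
\begin{equation}\label{e:hyp}
\sum_{e\in\cE}\sigma_e\alpha^{2a}\Big(|\del_e^aF_e|^2+\sum_{f\in\cE}\sigma_f\alpha^{2b}|\del_f^{b+1}\del_e^aF_e|^2\Big)\prec B^2.
\end{equation}
Then $\sum_{e\in\cE}\cS_e(F_e)\prec B$.
\end{lemma}

\begin{proof}
We may take the $F_e$ real. Let $\pi_e$ exchange $h_e$ and $h'_e$, and put $\nabla_e=(1-\pi_e)/2$. These are commuting orthogonal projections in $L^2$. We first show that if $v_e=\nabla_ev_e$ and $r$ is even, then
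\begin{equation}\label{e:meyer}
\Big\|\sum_ev_e\Big\|_r\lesssim A\log N,\qquad A=\Big\|\Big(\sum_{e,f}|\nabla_fv_e|^2\Big)^{1/2}\Big\|_r.
\end{equation}
This is a discrete Meyer inequality, in the spirit of \cite{LP}. Put $\mathsf N=\sum_{e\in\cE}\nabla_e$ and $\cR_t=(1+t\mathsf N)^{-1}$, which is a contraction on $L^r$. Let $u=\cR_t\sum_ev_e$. We have $\nabla_e(u^{r-1})=w_e\nabla_eu$ with $0\le w_e\le r(u^{r-2}+\pi_eu^{r-2})$. Since $v_e^2$ is invariant under $\pi_e$,
\[
\E u^r=\sum_e\E\big[w_e(v_e-t\nabla_eu)\nabla_eu\big]\le\frac1{4t}\sum_e\E[w_ev_e^2]\le\frac r{2t}\E\Big[u^{r-2}\sum_ev_e^2\Big].
\]
H\"older's inequality gives
\begin{equation}\label{e:energy}
\Big\|\cR_t\sum_ev_e\Big\|_r\lesssim t^{-1/2}\Big\|\Big(\sum_e|v_e|^2\Big)^{1/2}\Big\|_r.
\end{equation}
This extends to vector-valued $v_e$: pair them with an independent standard Gaussian vector and average. Now $1=\cR_1+\int_0^1\cR_t^2\mathsf N\,\rd t$, and
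\[
\cR_t^2\mathsf N\sum_ev_e=\cR_t\sum_e\Big(\cR_t\sum_f\nabla_fv_e\Big).
\]
The $e$-th bracket lies in the range of $\nabla_e$. Two applications of \eqref{e:energy} bound the $L^r$ norm of this expression by $CA/t$. It is also at most $N^2A$. Integrating in $t$, and using \eqref{e:energy} for the term $\cR_1$, proves \eqref{e:meyer}.

Let $g_e=\cS_e(F_e)$, and let $\E_e$ average over $h_e$. The cumulant expansion (see \cite{HKR}) and tameness give
\[
|\E_eg_e|\lesssim\E|h_e|^{D+2}\sup|\del_e^{D+1}F_e|\lesssim N^{-30}.
\]
Moreover $g_e-\E_eg_e=2\E[\nabla_eg_e\mid H]$. By Jensen's inequality it suffices to apply \eqref{e:meyer} to $v_e=\nabla_eg_e$. Expand to order $D$ in $h'_e-h_e$ and $h'_f-h_f$. By tameness the remainders are $O_\prec(N^{-30})$. Up to these, for $f\ne e$,
\[
\nabla_eg_e\prec\sigma_e^{1/2}\sum_{a\le2D}\alpha^a|\del_e^aF_e|,\qquad\nabla_f\nabla_eg_e\prec(\sigma_e\sigma_f)^{1/2}\sum_{a,b\le2D}\alpha^{a+b}|\del_f^{b+1}\del_e^aF_e|.
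\]
All these quantities have polynomially bounded moments, so \eqref{e:hyp} gives $A\le N^\tau B$. Markov's inequality finishes the proof.
\end{proof}

To verify \eqref{e:hyp} we use the following observation. Let $R$ be a monomial in the entries of $Y$, and let $\cV$ be a bounded set containing its indices and the endpoints of $e$. Then $\alpha^a\del_e^aR=\cO$, and
\begin{equation}\label{e:three}
\alpha^{a+b}\del_f^{b+1}\del_e^aR=
\begin{cases}
\alpha^{-1}\cO,&f\subset\cV,\\
\cO,&f\not\subset\cV,\ f\cap\cV\ne\emptyset,\\
\text{a sum of terms }\Lambda Y_{uc}Y_{vc'}\cO,&f\cap\cV=\emptyset,
\end{cases}
\end{equation}
where $u,v\in\cV$ and $c,c'\in f$. Indeed, any derivative of an entry of $Y$ is $\Lambda^{-1}$ times a polynomial in $G$, and $\alpha\le\Lambda$. In the second case, each monomial of $\del_fG_{uv}$ contains an off-diagonal entry. In the third case, each monomial of a derivative involving $\del_f$ contains two entries joining $\cV$ to $f$. The values of $f$ in the first case have total weight $\sum\sigma_f\prec\alpha^2$, and those in the second have total weight $O_\prec(1)$.

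\subsection{Entrywise estimates}\label{s:entry}

For $\delta\in[N^{-1},1]$ define the norm
\[
\|f\|=\|f\|_\delta=\max_n\frac{[f]_n}{\max(\theta^n,\delta)}=\max_{\ell\in\mathfrak L}|\ell(f)|,
\]
where $\mathfrak L$ is the bounded collection of functionals $\Delta_I/\max(\theta^{|I|-1},\delta)$. By \eqref{e:leib},
\[
\|fg\|\lesssim\|f\|\|g\|,\qquad\|f\|\lesssim[f]_0/\delta,\qquad\|\zeta\|\lesssim1.
\]
Put
\[
\Gamma^2=\frac1N+\max_{j,y}\frac{\Im G_{yy}(z_j)}{N\Im z_j}.
\]

\begin{lemma}\label{l:improve}
On the event $\Omega=\{\max_{u,v}\|Y_{uv}\|\le1\}$ we have, for all $a,x,y$ and $\ell\in\mathfrak L$,
\begin{align}
\|1+zm+m^2\|&\prec\Lambda^2,\label{e:i1}\\
\Big\|\sum_x(S\Pi)_{ax}Y_{xy}\overline{\ell(Y_{xy})}\Big\|&\prec\theta,\label{e:i2}\\
\|G_{xy}-\delta_{xy}m\|&\prec\theta^{1/2}\Lambda+\Gamma/\delta.\label{e:i3}
\end{align}
\end{lemma}

\begin{proof}
All error terms are measured in $\|\cdot\|$. On $\Omega$ we have $\cO\prec1$, and $\mu$, $m$ and $G_{xx}$ all equal $m_0+O(\theta\gamma)$. A Neumann series gives $\|1/G_{xx}\|\lesssim1$.

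\step{1}{fluctuation averaging} We claim that, on $\Omega$ and for admissible $b$,
\begin{equation}\label{e:fa}
\sum_xb_{ax}Z_{xx}\prec\Lambda^2,\qquad\sum_{x\ne y}b_{ax}\sum_k\cS_{xk}\big(G_{ky}\overline{\ell(Y_{xy})}\big)\prec\Lambda^2.
\end{equation}
Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $r=\lceil2/\tau\rceil$ put
\begin{equation}\label{e:cut}
\chi=\chi_0\Big(\sum_{u,v}\sum_{\ell'\in\mathfrak L}|N^{-\tau}\ell'(Y_{uv})|^{2r}\Big).
\end{equation}
On $\Omega$ this equals $1$ in a neighborhood of $H$, so we may insert it inside $\cS_{xk}$. On its support $\|Y_{uv}\|\lesssim N^\tau$. As a function of the variables $\ell'(Y_{uv})$, its derivative tensor of order $n$ has $\ell^1$ norm $O(N^{n\tau})$, by H\"older's inequality. So the resulting functions are tame.

Apply a functional from $\mathfrak L$ to \eqref{e:fa}, and split the sum into dyadic groups $A$ on which $|b_{ax}|\asymp w$; weights below $N^{-10}$ are negligible. Then $w\prec\alpha^2$ and $|A|\prec1/w$. Let $\cE$ consist of the entries in the rows of $A$, so that $\sum_{f\in\cE}\sigma_f\prec|A|$. By \eqref{e:three}, for each $u,v$,
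\[
\sum_{f\in\cE}\sigma_f\alpha^{2a+2b}\|\del_f^{b+1}\del_e^aY_{uv}\|^2\prec N^{C\tau}(1+|A|\Lambda^2)
\]
on the support of $\chi$. Write $G_{ky}=\delta_{ky}\mu+\Lambda Y_{ky}$, where $y=x$ for the first sum in \eqref{e:fa}. By the chain rule and Minkowski's inequality, the left side of \eqref{e:hyp} is
\[
\prec N^{C\tau}w^2\sum_{x\in A}\sum_k\sigma_{xk}(\Lambda^2+\delta_{ky})(1+|A|\Lambda^2)\prec N^{C\tau}\Lambda^4.
\]
Lemma~\ref{l:meyer} gives \eqref{e:fa}, since $\tau$ is arbitrary.

\step{2}{averages of diagonal entries} Taking $b=J$ gives $\langle Z\rangle\prec\Lambda^2$, and \eqref{e:i1} follows from Lemma~\ref{l:id}. The diagonal of \eqref{e:id} reads
\[
\big((1-m_0^2S)\Pi\by\big)_x=-m\Lambda^{-1}Z_{xx}+O_\prec(\theta\gamma).
\]
Apply $S\Theta_{m_0^2}$ and use \eqref{e:theta} and \eqref{e:fa}. We obtain
\begin{equation}\label{e:diag}
(S\Pi\by)_x\prec\Lambda/\gamma+\theta\lesssim\theta.
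\end{equation}

\step{3}{averages of squares} Fix $y$, and put $R_x=\overline{\ell(Y_{xy})}$ and $U_x=Y_{xy}R_x$. For $x\ne y$, \eqref{e:id} gives $U_x=-m\Lambda^{-1}Z_{xy}R_x+O_\prec(\Lambda)$. For any smooth $R$, the definition of $\cS$ gives
\begin{equation}\label{e:comm}
Z_{xy}R=\sum_k\cS_{xk}(G_{ky}R)+\sum_k\sum_{p=1}^D\frac{\kappa_{p+1}(xk)}{p!}\big[\del_{xk}^p(G_{ky}R)-R\,\del_{xk}^pG_{ky}\big].
\end{equation}
Take $R=R_x$. In the double sum, $k=y$ contributes $O(s_{xy}/\Lambda)$. For $k\ne y$, the entries $G_{ky}$, $G_{xy}$ and all their derivatives in $h_{xk}$ are $O(\Lambda)$. So the terms with $p\ge2$, and the term $k=x$, contribute $O(\alpha\Lambda)$. For $p=1$ and $k\ne x,y$,
\[
\del_{xk}R_x=-\overline{\ell(G_{xx}Y_{ky}+G_{xk}Y_{xy})}=-\bar m_0R_k+O(\theta\gamma).
\]
Hence, for all $x$,
\[
\big((1-|m_0|^2S)U\big)_x=-\mathbf 1_{x\ne y}\,\frac m\Lambda\sum_k\cS_{xk}(G_{ky}R_x)+O_\prec\Big(\theta\gamma+\frac{s_{xy}}{\Lambda^2}+\delta_{xy}\Big).
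\]
Apply $S\Theta_{|m_0|^2}$. For the last two errors use the entrywise bound in \eqref{e:theta}. The result is $S\Pi U\prec\Lambda/\gamma+\theta+\alpha^2/\Lambda^2$, which is \eqref{e:i2}.

\step{4}{individual entries} Let $\Lambda_o=\theta^{1/2}\Lambda+\Gamma/\delta$. Apply $\ell$ to \eqref{e:i2}, and use the Ward identity for the part coming from $J$. This gives $\Lambda^2\sum_ks_{xk}|\ell(Y_{ky})|^2\prec\Lambda_o^2$. For $k,l\ne x$ we have $G^{(x)}_{kl}=G_{kl}+O(\Lambda^2)$. So \eqref{e:schur} and \eqref{e:lde}, applied after each functional $\ell$, give $G_{xy}\prec\Lambda_o$ for $x\ne y$. Using them again together with \eqref{e:diag}, we get $-1/G_{xx}=z+m+O_\prec(\Lambda_o)$. Multiplying by $mG_{xx}$ and using \eqref{e:i1} yields $G_{xx}-m\prec\Lambda_o$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:weak}]
For $\eta=20$, \eqref{e:schur}, \eqref{e:lde} and the Ward identity give $G_{xy}\prec\alpha$ for $x\ne y$, and
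\[
G_{xx}=-\Big(z+\sum_ks_{xk}G_{kk}\Big)^{-1}+O_\prec(\alpha).
\]
This equation is a contraction in the supremum norm, so $G_{xx}-\msc\prec\alpha$.

Now decrease $\eta$ in steps of $N^{-10}$. By Lipschitz continuity we may assume at each step that $\max|G_{xy}-\delta_{xy}m|\le\Lambda/2$ and $|m-\msc|\le N^{\fc/4}\Lambda$. By the definition of $\cD$, this implies $\Gamma\lesssim N^{\fc/8}\alpha$. Apply Lemma~\ref{l:improve} with the single point $z$, with $m_0=\msc(z)$ and $\delta=1$, and with $\mu$ ranging over an $N^{-10}$-net. This gives the first two bounds.

Since $1+zm+m^2=(m-\msc)(m-1/\msc)$, the value $m$ lies within $N^\tau\Lambda$ of one of the two roots. Their distance $|z^2-4|^{1/2}$ is increasing in $\eta$. As long as it exceeds $4N^\tau\Lambda$, continuity keeps $m$ near $\msc$. Afterwards $|m-\msc|\le5N^\tau\Lambda$ holds automatically. This closes the induction.
\end{proof}

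\begin{lemma}\label{l:entry}
Let $\Psi\in[N^{-1/2},N^{\fc/4}\alpha]$ be deterministic. On the event $\{\Gamma\le\Psi,\ [m-\mu]_0\le\Psi\}$ we have $[Y_{uv}]_0\prec1$ and $[Y_{uv}]_n\prec\Psi/\Lambda$ for $n\ge1/\fc$. Moreover, if $|I|,|I'|\ge1+1/\fc$, then
\[
\sum_x(S\Pi)_{ax}\,\Delta_IY_{xy}\,\overline{\Delta_{I'}Y_{xy}}\prec\theta\,\Psi^2/\Lambda^2.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{p:weak}, $\max\|Y_{uv}\|_1\le1/2$ w.o.p.\ on this event. Suppose that $\max\|Y_{uv}\|_{2\delta}\le1/2$. Then $\Omega$ holds for the parameter $\delta$, and \eqref{e:i3} gives $\|Y_{uv}\|_\delta\prec\theta^{1/2}+\Psi/(\Lambda\delta)$. We can therefore keep halving $\delta$ until $\delta\asymp N^\tau\Psi/\Lambda$. Since $\theta^n\le1/N\le\delta$ for $n\ge1/\fc$, the claims follow from the definition of the norm and from \eqref{e:i2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}(i)]
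Take $K\ge1/\fc$. Use the reference points together with $z$ and $\bar z$, and for the second bound also $z'$ and $\bar z'$. Proposition~\ref{p:weak} gives $\Gamma\prec\alpha$. By a union bound over a fine net of $\mu$ and over dyadic $\Psi$, Lemma~\ref{l:entry} applies with $\mu=m$ and $\Psi\asymp\Gamma$. By \eqref{e:newton}, we obtain the claims with $\Gamma$ in place of $\Psi(z)$ and $\Psi(z)+\Psi(z')$.

It remains to bound $\Gamma$. By \eqref{e:lagr} and Proposition~\ref{p:weak},
\begin{equation}\label{e:Aprime}
A'_{G_{xy}}=\delta_{xy}+O_\prec(\Lambda/\varrho).
\end{equation}
As $A_{G_{yy}}$ has real coefficients, $\Im G_{yy}(z)\prec\Im m(z)+\Gamma$. The reference points contribute $O(1/(N\varrho))$ to $\Gamma^2$. So for the configuration containing only $z$, $\bar z$ and the reference points, $\Gamma^2\prec\Psi(z)^2+\Gamma/(N\eta)$. Hence
\begin{equation}\label{e:Gamma}
\Gamma\prec\Psi(z).
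\end{equation}
For the larger configuration this gives $\Gamma\prec\Psi(z)+\Psi(z')$.
\end{proof}

\subsection{Proof of the self-consistent equation}

In this subsection the configuration consists of the reference points and one point $z\in\cD(m_0)$, and $[\mu-\msc]_0\le N^{\fc/8}\Lambda$. Let $\Psi$ be the deterministic number obtained from $\Psi(z)$ by replacing $\Im m(z)$ with the modulus of the imaginary part of the corresponding $\mu_j$. Put $\psi=\Psi/\Lambda\le1$ and
\[
\Omega_0=\{[m-\mu]_0\le N^{-10}\},\qquad\Omega_1=\{[m-\mu]_0\le2\Psi\}.
\]
Define two classes of random functions of $j$:
\begin{align*}
f\in\cB&\quad\text{if}\quad[f]_0\prec1\ \text{ and }\ [f]_n\prec\psi\ \text{ for all }n\ge n(f),\\
f\in\cI&\quad\text{if}\quad[f]_0\prec\psi\ \text{ and }\ [f]_n\prec\psi^2\ \text{ for all }n\ge n(f).
\end{align*}
The threshold $n(f)$ may depend on $\varepsilon$ and on the form of the expression $f$, but not on $K$. By \eqref{e:leib}, $\cB\cB\subset\cB$ and $\cB\cI\subset\cI$. On $\Omega_1$ we have $\Gamma\prec\Psi$ by \eqref{e:Gamma}. So by Lemma~\ref{l:entry}, every local polynomial belongs to $\cB$ on $\Omega_1$.

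Every element of $\cP$ is a finite sum of terms $\zeta^i\sum_\bx a(\bx)R(\bx)$. Here $R$ is a monomial in the entries of $Y$, and the \emph{weight} $a$ is $1/N$ times an $O_\prec(1)$ function times a product of admissible matrices along a tree. If one coordinate of $\bx$ is fixed, the sum of $|a|$ over the others is $O_\prec(1/N)$. Below, $x,y,u,v$ denote coordinates of $\bx$, not necessarily different ones.

\begin{proposition}\label{p:fluct}
On $\Omega_0$, for any weight $a$ and monomial $R$,
\[
\sum_\bx a(\bx)\sum_k\cS_{xk}(G_{ky}R)\in\Lambda^2\cI.
\]
In particular $\langle Z\rangle\in\Lambda^2\cI$.
\end{proposition}

\begin{proof}
Insert inside $\cS_{xk}$ the cutoff \eqref{e:cut} with $\delta=1$, and also
\[
\tilde\chi=\chi_0\Big(\Psi^{-2}\sum_j|m(z_j)-\mu_j|^2\Big).
\]
The support of $\tilde\chi$ lies in $\Omega_1$. There, w.o.p., the first cutoff equals $1$ near $H$, so it plays no role in \eqref{e:hyp}. On $\Omega_0$ we have $\tilde\chi=1$ near $H$.

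By the Ward identity, every derivative of $m(z_j)$ of positive order is $O(\Gamma^2)$ when the entries of $G$ are bounded. On the support of the first cutoff, $\Gamma^2\lesssim\max_j(N|\Im z_j|)^{-1}\lesssim\Psi$. This shows that our functions are tame, for $\tau$ small depending on $R$. On $\Omega_1$ we have $\Gamma^2\prec\Psi^2$, so every derivative of $\tilde\chi$ of positive order is $O_\prec(\Psi)$.

Put $\omega=1$ if $n=0$, and $\omega=\psi$ if $n$ is large. For any monomial $R'$ we claim that, on $\Omega_1$,
\begin{equation}\label{e:claim}
\alpha^a[\del_e^aR']_n\prec\omega,\qquad\sum_f\sigma_f\alpha^{2a+2b}[\del_f^{b+1}\del_e^aR']_n^2\prec N\Psi^2\omega^2.
\end{equation}
The first bound holds because $\cO\in\cB$. For the same reason, the first two cases of \eqref{e:three} contribute $O_\prec(\omega^2)$ to the second bound, and $N\Psi^2\ge1$. In the third case, for large $n$, each term of \eqref{e:leib} puts a high order difference on one of the three factors. Hence
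\[
[\Lambda Y_{uc}Y_{vc'}\cO]_n\prec\omega\Lambda\big([Y_{uc}]_0+[Y_{vc'}]_0\big),
\]
and this is also true for $n=0$. The Ward identity gives $\Lambda^2\sum_c[Y_{uc}]_0^2\prec N\Psi^2$. As the row sums of $\sigma$ are $O_\prec(1)$, this proves \eqref{e:claim}. Since $\sum_f\sigma_f\prec N$, the bounds \eqref{e:claim} also hold for $\tilde\chi R'$.

Apply $\Delta_I$ with $|I|=n+1$, write $G_{ky}R=\delta_{ky}\mu R+\Lambda Y_{ky}R$, and let $\cE$ be the set of all entries. By Cauchy--Schwarz in the coordinates other than $x$, the left side of \eqref{e:hyp} is
\[
\prec\frac1N\sum_\bx|a(\bx)|\sum_k\sigma_{xk}(\Lambda^2+\delta_{ky})\,N\Psi^2\omega^2\prec\Lambda^2\Psi^2\omega^2.
\]
Lemma~\ref{l:meyer} gives the bound $\Lambda\Psi\omega=\Lambda^2\psi\omega$, as required.
\end{proof}

A \emph{block} is an expression
\[
\mathsf B=\sum_\bx a(\bx)R(\bx)\,(S\Pi U)_x,\qquad\text{where }U_k=Y_{kk}\ \text{ or }\ U_k=Y_{ky}Y_{kv}.
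\]

\begin{proposition}\label{p:reduce}
On $\Omega_0$, every $f\in\cP$ satisfies $[f]_n\prec\psi^2$ for $n\ge n(f)$. Every block belongs to $\theta(\cP+\cI)$.
\end{proposition}

\begin{proof}
On $\Omega_0$ we may replace $m$ by $\mu$, and $\langle Y\rangle$ by zero, with negligible errors. Combining \eqref{e:id}, \eqref{e:comm} and Proposition~\ref{p:fluct} gives the expansion
\begin{equation}\label{e:master}
\begin{split}
\sum_\bx aY_{xy}R={}&\mu^2\sum_\bx a\,\delta_{xy}(S\Pi\by)_xR\\
&-\frac\mu\Lambda\sum_\bx a\sum_k\sum_{p=1}^D\frac{\kappa_{p+1}(xk)}{p!}\big[\del_{xk}^p(G_{ky}R)-R\,\del_{xk}^pG_{ky}\big]+\Lambda(\cP+\cI).
\end{split}
\end{equation}
Each factor of $R$ that is differentiated becomes $\Lambda^{-1}$ times a polynomial in $G$.

\step{1}{reduce to blocks} The first term of \eqref{e:master} is $\mu^2$ times a block. Consider a term of the second line with $p\ge2$, in which $n$ factors of $R$ are differentiated, $1\le n\le p$. Its prefactor is $\alpha^{p-1}\Lambda^{-1-n}$. An undifferentiated $G_{ky}$, and any factor of $R$ differentiated exactly once, supplies an entry of $G$ joining $k$ to a coordinate of $\bx$. There are at least two such entries if $n=p$, and at least one if $n=p-1$. By \eqref{e:rule}, in all cases the term lies in $(\alpha/\Lambda)^{p-1}\cP\subset\theta\cP$.

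The terms with $p=1$ have the form
\[
\Lambda^{-2}\sum_\bx a\,\cO\sum_k\frac{s_{xk}}{1+\delta_{xk}}G_{ky}G_{kv},
\]
where $\cO$ does not depend on $k$. Up to $(\alpha/\Lambda)^2\cP$, we may drop $\delta_{xk}$ and replace $\Lambda^{-2}G_{ky}G_{kv}$ by $Y_{ky}Y_{kv}$. Write $S=S\Pi+J$. The first part gives blocks, multiplied by polynomials in $\zeta$. The second part lies in $\cI$, because $[N^{-1}\sum_kY_{ky}Y_{kv}]_0\prec\psi^2$ by the Ward identity.

\step{2}{expand a block} Let $b=\gamma S\Theta_{m_0^2}$. By \eqref{e:theta}, $b$ is admissible, $b_{xk}\lesssim\gamma\alpha^2$, and
\[
\gamma\mathsf B=\sum_\bx aR\sum_kb_{xk}\big(U_k-m_0^2(SU)_k\big).
\]
Since $\mu^2-m_0^2=\theta\gamma\,\cO$ and $\Lambda\le\theta\gamma$, the claim about blocks will follow from
\begin{equation}\label{e:block}
\sum_\bx aR\sum_kb_{xk}\big(U_k-\mu^2(SU)_k\big)\in\Lambda(\cP+\cI)+\theta\gamma\cP.
\end{equation}
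Apply \eqref{e:master} with the weight $a(\bx)b_{xk}$ to the factor $Y_{kk}$ or $Y_{ky}$ of $U_k$, expanding at the index $k$. Call the new summation index $l$.

First consider the terms in which $k$ or $l$ equals a coordinate $u$ of $\bx$. We use $b_{xk}\lesssim\gamma\alpha^2$; if $l=u$, the sum over $k$ is then carried by $\kappa_{p+1}(ku)$. At most $p$ factors of $Y$ are differentiated. So these terms lie in $\gamma\alpha^{p+1}\Lambda^{-p-1}\cP\subset\theta\gamma\cP$. The same argument handles the first term of \eqref{e:master} when $U_k=Y_{ky}Y_{kv}$, and the coinciding terms of $(SU)_k$.

We may now assume that $k$ and $l$ differ from all coordinates of $\bx$. Then every factor of $R$ that is differentiated in $h_{kl}$ becomes $\Lambda\cO$.

If $U_k=Y_{kk}$, the first term of \eqref{e:master} cancels $\mu^2(SU)_k$. In each remaining term $R$ is differentiated, which cancels the prefactor $\Lambda^{-1}$. The terms with $p\ge2$ therefore lie in $\alpha\cP$. The term with $p=1$ contains $\sum_ls_{kl}G_{lk}$, and lies in $\Lambda\cP$ by \eqref{e:rule}.

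If $U_k=Y_{ky}Y_{kv}$, then $G_{ly}$ and its derivatives are $\Lambda\cO$, while the derivatives of $Y_{kv}$ are $\cO$. A term in which $n$ factors of $R$ are differentiated thus lies in $\alpha^{p-1}\Lambda^n\cP$. Only $p=1$, $n=0$ remains, and it contributes
\[
\mu\sum_l\frac{s_{kl}}{1+\delta_{kl}}Y_{ly}\big(G_{kk}Y_{lv}+G_{kl}Y_{kv}\big)=\mu^2\sum_ls_{kl}Y_{ly}Y_{lv}+\Lambda\cO.
\]
This cancels $\mu^2(SU)_k$, and \eqref{e:block} follows.

\step{3}{iterate} A term of $\cP$ without factors of $Y$ is a polynomial in $\zeta$. So Steps 1 and 2 show that $\cP\subset\mathbb C[\zeta]+\theta\cP+\cI$. After $\lceil1/\fc\rceil$ iterations the remainder is $O_\prec(1/N)$, and it lies in $\cI$. Hence $\cP\subset\mathbb C[\zeta]+\cI$. The degrees and the number of terms do not depend on $K$. Divided differences of high order annihilate the polynomial part.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}(ii) and (iii)]
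By a union bound over an $N^{-11}$-net of $\mu$, we may work on $\Omega_0$. Lemma~\ref{l:id} and Proposition~\ref{p:fluct} give $P:=1+zm+m^2\in\Lambda^2(\cP+\cI)$. So $[P]_n\prec\Psi^2$ for $n\ge n(P)$, by Proposition~\ref{p:reduce}. Since $[1/\mu]_i\lesssim\varrho^i$, \eqref{e:leib} gives $[P/\mu]_K\prec\Psi^2$ when $K\ge n(P)+1/\fc$. As $P/m=z+m+1/m$, part (ii) follows from \eqref{e:newton}.

For (iii), note that $\del_{xy}\cL=2G_{xy}/(1+\delta_{xy})$. Each monomial of $\del^3_{xy}\cL$ contains $G_{xy}$, so $p=3$ contributes an element of $\alpha\Lambda\cP$ to $V$. Larger $p$ contribute $\alpha^2\cP$. Up to a diagonal correction in $\alpha^2\cP$, the term $p=2$ is
\[
-\frac1N\sum_{x,y}(S\Pi)_{xy}(G_{xx}G_{yy}+G_{xy}^2)=-\frac{\Lambda^2}N\sum_{x,y}(S\Pi)_{xy}(Y_{xx}Y_{yy}+Y_{xy}^2)+\alpha^2\cP,
\]
because the rows and columns of $S\Pi$ sum to zero. The last sum consists of two blocks. So $V\in\theta\Lambda^2(\cP+\cI)$, and (iii) follows as before. Only finitely many expressions have occurred, and we fix $K$ above all their thresholds.
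\end{proof}

\subsection{Proof of Theorem \ref{t:rig}}

\begin{proposition}\label{p:fine}
Let $z\in\cD$ with $|z-2|\le\varrho^2/10$, and put $w=z-\tL$. Then
\begin{gather}
\Psi^2\prec\frac{\Im\sqrt w}{N\eta}+\frac1{(N\eta)^2},\qquad|m-m_c|\prec|w|^{1/2}+\Psi,\label{e:fine1}\\
\Im m(z)=(1+O(\theta))\Im\sqrt w+O_\prec\Big(\min\Big\{\frac1{N\eta},\frac{\Psi^2}{|w|^{1/2}}\Big\}\Big).\label{e:fine2}
\end{gather}
\end{proposition}

\begin{proof}
We have $|\msc+1|^2=|\msc||z-2|$, so $z\in\cD(-1)$. Since $\Xi''=2+O(\theta)$, we can write $\Xi=\tL+\phi^2$ on the disc of radius $\varrho$ around $-1$. Here $\phi$ is analytic, real on the real axis, vanishes at $m_c$, and satisfies $\phi'=1+O(\theta)$. The number $u=\phi(m(z))$ then has $\Im u=(1+O(\theta))\Im m>0$.

By Proposition~\ref{p:main}(ii), $u^2-w\prec\Psi^2$. This gives the bound on $m-m_c$. Both $u$ and $\sqrt w$ lie in the upper half plane, so
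\[
|\Im u-\Im\sqrt w|\le\min_\pm|u\pm\sqrt w|\prec\min\{\Psi,\Psi^2/|w|^{1/2}\}.
\]
Also $\Im\sqrt w\gtrsim\eta/\varrho$. Inserting $\Im m\prec\Im\sqrt w+\Psi$ into the definition of $\Psi$ now gives the first bound of \eqref{e:fine1}. Finally, that bound shows that the last minimum is $O_\prec(1/(N\eta))$: use its first entry if $|w|^{1/2}\le1/(N\eta)$, and its second entry otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rig}]
For a symmetric matrix $X$ with independent centered entries bounded by $\sigma_*$, and with row sums of variances at most $1$, we have $\bP(\|X\|\ge4+t)\le N\exp(-ct^2/\sigma_*^2)$ by \cite[Remark 3.13]{BvH}. After truncating the entries, this gives $\|H\|\le10$ w.o.p.

Take $\eta=N^{-2/3}$. An eigenvalue at $E$ forces $\Im m(E+\ri\eta)\ge N^{-1/3}$. For $\tL+N^{-2/3+\tau}\le E\le2+\varrho^2/20$, Proposition~\ref{p:fine} gives $\Im m\prec N^{-1/3-\tau/2}$, so there is no eigenvalue in this range.

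For $2+\varrho^2/20\le E\le10$, use the center $m_0=\msc(E)$. Then $m_0+1\gtrsim\varrho$ and $m-m_0\prec\Lambda$. So $\Re\Xi'\gtrsim\varrho$ on the segment from $\Re m$ to $m$. The imaginary part of Proposition~\ref{p:main}(ii) gives
\[
\varrho\Im m\prec N^{-1/3}\Im m+N^{-2/3}.
\]
Since $\varrho\ge N^{-1/3+\fc}$, we get $\Im m\prec N^{-1/3-\fc}$. A union bound over a fine net of $E$ now shows that $\lambda_1\le\tL+N^{-2/3+\tau}$ w.o.p.

For the lower bound put $\kappa=N^{-2/3+\tau}$ and $E=\tL-\kappa$. By \eqref{e:fine2},
\[
\sum_i\frac{\eta^2}{(\lambda_i-E)^2+\eta^2}\gtrsim N^{\tau/2}.
\]
The terms with $|\lambda_i-E|\ge\kappa$ contribute at most $2\eta^2N\Im m(E+\ri\kappa)/\kappa\lesssim N^{-\tau/2}$. So at least $cN^{\tau/2}$ eigenvalues exceed $\tL-2\kappa$.
\end{proof}

\section{Edge statistics of $H(t)$}\label{s:dbm}

Let $\mathsf W$ be a GOE matrix independent of $H$, and define
\[
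H(t)=\sqrt{1-t}\,H+\sqrt{\frac{tN}{N+1}}\,\mathsf W,\qquad0\le t\le t_*:=N^{-1/3+\fc/4}.
\]
Its variance profile is $(1-t)S+t\hat S$, where $\hat s_{xy}=(1+\delta_{xy})/(N+1)$. The matrix $\hat S$ is stochastic and $\hat S\Pi=\Pi/(N+1)$. Since $\sigma\mapsto\sigma^2/(1-\sigma^2)$ is convex, the parameter $\fg$ increases by at most $O(N^{-2})$. Hence $H(t)$ satisfies \eqref{e:standing} uniformly in $t$, and all of Section~\ref{s:rig} applies to it with the same parameters. We write $\lambda_i(t)$ and $\tL_t$ for its eigenvalues and its random edge. From now on
\[
\fd=\fc/100,\qquad\eta_1=N^{-2/3+4\fd}.
\]

\begin{theorem}\label{t:dbm}
For fixed $k$, the vector $N^{2/3}(\lambda_i(t_*)-\tL_{t_*})_{i\le k}$ converges in distribution to $(\mathsf a_i)_{i\le k}$.
\end{theorem}

We use the following result of Landon and Yau, stated for the upper edge.

\begin{theorem}[{\cite[Definition 2.1, Theorem 2.2 and Section 5]{LY}}]\label{t:LY}
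Let $X$ be a deterministic symmetric matrix of bounded norm with Stieltjes transform $m_X$. Let $E_0\in\mathbb R$ and $\eta_*=N^{-\phi_*}$ with $0<\phi_*\le2/3$. Assume that $X$ has no eigenvalue above $E_0+\eta_*$, and that for $0\le\kappa\le1$,
\begin{align}
\Im m_X(E_0-\kappa+\ri\eta)&\asymp\sqrt{\kappa+\eta},&&\eta_*+\sqrt{\eta_*\kappa}\le\eta\le10,\label{e:in}\\
\Im m_X(E_0+\kappa+\ri\eta)&\asymp\eta/\sqrt{\kappa+\eta},&&\eta_*\le\eta\le10.\label{e:out}
\end{align}
Fix $\sigma>0$ and let $N^\sigma\sqrt{\eta_*}\le T\le N^{-\sigma}$. Let $m_{\rm fc}(z)=m_X(z+Tm_{\rm fc}(z))$ be the Stieltjes transform of the free convolution, and let $E_+$ be its upper edge. Put
\[
\xi_+=E_++Tm_{\rm fc}(E_+),\qquad\mathfrak a=(T^3|m_X''(\xi_+)|/2)^{-1/3}.
\]
Then $\mathfrak aN^{2/3}(\lambda_i(X+\sqrt T\,\mathsf W)-E_+)_{i\le k}$ converges in distribution to $(\mathsf a_i)_{i\le k}$. Moreover, at $z=E_++\ri\eta$ with $N^{-2/3+\sigma}\le\eta\le1$, the Stieltjes transform of $X+\sqrt T\,\mathsf W$ equals $m_{\rm fc}(z)+O_\prec(1/(N\eta))$. Both statements are uniform in $X$.
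\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:dbm}]
Write $H(t_*)=\sqrt{1-t_*}\,(H+\sqrt T\,\mathsf W)$, so that $T=t_*+O(t_*^2)$. We condition on $H$, and take $X=H$, $E_0=\tL$ and $\eta_*=N^{-2/3+\fc/8}$.

\step{1}{regularity} W.o.p.\ no eigenvalue exceeds $\tL+\eta_*$, by Theorem~\ref{t:rig}. The points in \eqref{e:in} belong to $\cD$, since there $N\alpha^2\eta\gtrsim N^{9\fc}(\sqrt{\kappa+\eta}+\Lambda)$. They also satisfy $N\eta\sqrt{\kappa+\eta}\ge N^{3\fc/16}$. So \eqref{e:in} follows from \eqref{e:fine2} if $\kappa+\eta\le\varrho^2/20$, and from Proposition~\ref{p:weak} otherwise. This argument works up to $\eta=20$.

For the points in \eqref{e:out}, we have $|\tL+\kappa+\ri\eta-\lambda_i|\asymp|\tL+\ri(\kappa+\eta)-\lambda_i|$ for all $i$. Therefore
\[
\frac{\Im m(\tL+\kappa+\ri\eta)}\eta\asymp\frac{\Im m(\tL+\ri(\kappa+\eta))}{\kappa+\eta},
\]
and \eqref{e:out} follows from \eqref{e:in}.

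\step{2}{the free convolution} On the disc $|\xi-\tL-T^2/4|\le T^2/8$, the function $m(\xi)-\sqrt{\xi-\tL}$ is analytic. Its imaginary part is $O(TN^{-\fc/8})$. Indeed, for $|\Im\xi|\ge\eta_*$ this is \eqref{e:fine2}, and for $|\Im\xi|\le\eta_*$ both imaginary parts are $O(\eta_*/T)$. By the interior estimates for harmonic functions, its $n$-th derivative is $O(T^{1-2n}N^{-\fc/8})$ on the concentric disc of half the radius, for $n=1,2,3$.

Put $\mathsf z(\xi)=\xi-Tm(\xi)$. By \cite{Bi}, $\xi_+$ is the unique zero of $\mathsf z'$ to the right of $\lambda_1$, and $E_+=\mathsf z(\xi_+)$. Also $m_{\rm fc}(z)=(\xi-z)/T$, where $\xi$ is the unique solution of $\mathsf z(\xi)=z$ in the upper half plane. The derivative bounds give
\[
\xi_+-\tL=\frac{T^2}4\big(1+O(N^{-\fc/8})\big),\qquad\mathsf z''(\xi_+)=\frac2{T^2}\big(1+O(N^{-\fc/8})\big),
\]
and $\mathsf z'''=O(T^{-4})$ near $\xi_+$. Thus $\mathfrak a=1+o(1)$. Inverting $\mathsf z$ near $\xi_+$ gives
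\begin{equation}\label{e:fc}
\Im m_{\rm fc}(E_++\ri\eta_1)=\sqrt{\eta_1/2}\,\big(1+O(N^{-\fc/8}+\sqrt{\eta_1}/T)\big).
\end{equation}

\step{3}{identify the edge} Proposition~\ref{p:weak} and $m(\xi_+)-m(\xi_++\ri T^2)=O(T)$ give $m(\xi_+)=-1+O_\prec(\Lambda)$. Hence $E_*:=\sqrt{1-t_*}\,E_+=2+O_\prec(\Lambda^2)$. So \eqref{e:fine2} applies to $H(t_*)$ at the point $\sqrt{1-t_*}\,(E_++\ri\eta_1)$. Compare it with \eqref{e:fc} and the local law in Theorem~\ref{t:LY}. Since $N\eta_1^{3/2}=N^{6\fd}$, we obtain
\[
\Im\sqrt{(E_*-\tL_{t_*})/\eta_1+\ri}=\Im\sqrt\ri+O_\prec(N^{-6\fd}).
\]
The function $x\mapsto\Im\sqrt{x+\ri}$ has negative derivative. Therefore $E_*-\tL_{t_*}\prec N^{-2/3-2\fd}$, and the claim follows from Theorem~\ref{t:LY}.
\end{proof}

\section{Comparison}\label{s:comp}

Fix real numbers $s_1,\dots,s_k$, and put
\[
p_t(\sigma)=\bP\big(N^{2/3}(\lambda_i(t)-\tL_t)\ge s_i+\sigma,\ 1\le i\le k\big).
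\]

\begin{theorem}\label{t:comp}
For every fixed $\sigma>0$, we have $p_{t_*}(\sigma)-o(1)\le p_0(0)\le p_{t_*}(-\sigma)+o(1)$.
\end{theorem}

The variables $\mathsf a_i$ have no atoms, so Theorem~\ref{t:TW} follows from Theorems~\ref{t:dbm} and~\ref{t:comp}.

To prove Theorem~\ref{t:comp} we construct a test function that finds the edge by itself. Let $\eta_0=N^{-2/3-20\fd}$. For $E$ in $\mathcal J=[2-\Lambda^2/\theta,\,2+\Lambda^2/\theta]$, define
\[
\omega_0=E+\ri\eta_1,\quad\omega_0'=\omega_0+\eta_1,\qquad\omega_i=E+s_iN^{-2/3}+\ri\eta_0,\quad\omega_i'=E+\eta_1+\ri\eta_0.
\]
These points, and the horizontal segments between them, lie in the domain of Proposition~\ref{p:fine}. For $0\le i\le k$ put
\[
X_i(E)=N\Im\int_{\omega_i}^{\omega_i'}m(z)\,\rd z=\Im\big(\cL(\omega_i)-\cL(\omega_i')\big).
\]
Let $\iota(x)=\int_x^{x+1}\Im\sqrt{y+\ri}\,\rd y$, which has negative derivative. Let $\phi_0\ge0$ be smooth and supported in $[-1,1]$, with $\int\phi_0=|\iota'(0)|$. For $i\ge1$, let $\phi_i$ be smooth and nondecreasing, equal to $0$ below $i-2/3$ and to $1$ above $i-1/3$. Define
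\[
\Phi(X)=\phi_0\big(N^{-\fd}X_0-N^{5\fd}\iota(0)\big)\prod_{i=1}^k\phi_i(X_i/\pi),\qquad F(H)=N^{2/3+\fd}\int_{\mathcal J}\Phi(X(E))\,\rd E.
\]
The function $\Phi$ has bounded derivatives, and $F$ does not refer to $\tL$.

\begin{proposition}\label{p:comp}
We have $\frac{\rd}{\rd t}\E F(H(t))\prec N^{1/3-\fc+40\fd}$, uniformly for $0<t\le t_*$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:comp}]
The following statements hold w.o.p.\ for each matrix $H(t)$, and we omit $t$. By \eqref{e:fine2},
\[
N^{-6\fd}X_0(E)=(1+O(\theta))\,\iota\big((E-\tL)/\eta_1\big)+O_\prec(N^{-6\fd}).
\]
Put $\ell=N^{-2/3-\fd}$. It follows that $\Phi$ and its derivatives vanish at $X(E)$ unless
\begin{equation}\label{e:window}
|E-\tL|\lesssim\ell.
\end{equation}
In this window the argument of $\phi_0$ equals $\iota'(0)(E-\tL)/\ell+o(1)$. So the factor $\phi_0$, integrated against $N^{2/3+\fd}\rd E$, has total mass $1+o(1)$.

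Let $E$ satisfy \eqref{e:window}, and let $i\ge1$. By Theorem~\ref{t:rig}, no eigenvalue exceeds $E+\eta_1/2$. Each eigenvalue $\lambda$ contributes a number in $[0,1]$ to $X_i/\pi$. If $|\lambda-\Re\omega_i|\ge\ell$, this number differs from $\mathbf 1(\lambda\ge\Re\omega_i)$ by at most
\[
C\,\frac{\eta_0}\ell\,\frac{\eta_1^2}{(\lambda-\tL)^2+\eta_1^2}.
\]
These errors sum to $C(\eta_0/\ell)N\eta_1\Im m(\tL+\ri\eta_1)\prec N^{-13\fd}$. So $\phi_i(X_i/\pi)$ lies between the indicators of $N^{2/3}(\lambda_i-\tL)\ge s_i\pm CN^{-\fd}$. As $0\le F\le N$, we get
\[
p_t(\sigma)-o(1)\le\E F(H(t))\le p_t(-\sigma)+o(1)
\]
for every fixed $\sigma>0$. Proposition~\ref{p:comp} gives $\E F(H(t_*))-\E F(H)\prec N^{-7\fc/20}$. The theorem follows by using these bounds with shifted values of the $s_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:comp}]
All quantities now refer to $H(t)$, including the variances $s_e$ and the cumulants $\kappa_p(e)$. Differentiating in $t$ and applying the cumulant expansion gives
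\begin{equation}\label{e:gen}
\frac{\rd}{\rd t}\E F=-\frac1{2(1-t)}\,\E\Big[\sum_e(s_e-\hat s_e)\del_e^2F+\sum_e\sum_{p=3}^{D+1}\frac{\kappa_p(e)}{(p-1)!}\del_e^pF\Big]+O(N^{-1}).
\end{equation}
For the remainder, note that the entries of $G$ stay $O_\prec(1)$ when one entry of the matrix is changed by $O(N^\tau\alpha)$, by the resolvent expansion. So each fixed derivative of $F$ is $O_\prec(N)$ for such matrices, and it is polynomially bounded everywhere. The remainder is therefore $O_\prec(N^2\alpha^D)$.

We estimate the bracket in \eqref{e:gen} w.o.p. Only energies in the window \eqref{e:window} contribute, and its length cancels the prefactor $N^{2/3+\fd}$ of $F$. Put $\Psi_0=N^{-1/3+20\fd}$. At the points $\omega_i$ and $\omega'_i$, Proposition~\ref{p:fine} gives $\Psi\prec\Psi_0$ and $m-m_c\prec\Psi_0$. By Proposition~\ref{p:main}(i) and \eqref{e:Aprime},
\begin{equation}\label{e:imG}
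\Im G_{xy}=\delta_{xy}\Im m+\Im G^\circ_{xy}+O_\prec(\theta\Psi_0)\prec\Psi_0.
\end{equation}
Since $\del_e^p\cL$ is a real polynomial in the entries of $G$, we get $\del_e^pX_i\prec\Psi_0$ for all $p\ge1$. Because $\sum_e|\hat s_e-1/N|\lesssim1$, we may replace $\hat s_e$ by $1/N$ in \eqref{e:gen}, at a cost $O_\prec(\Psi_0)$. The coefficients are then of the form $c_p(e)$ in Proposition~\ref{p:main}(iii). We expand $\del_e^p\Phi(X)$ by the chain rule.

\step{1}{higher derivatives of $\Phi$} These terms contain at least two derivatives of the $X_i$. For $p\ge3$ their total is $O_\prec(N\alpha\Psi_0^2)$. For $p=2$, the diagonal entries contribute $O_\prec(N\alpha^2\Psi_0^2)$. The others give sums
\[
\sum_{x\ne y}(S\Pi)_{xy}\Im G_{xy}(z)\Im G_{xy}(z'),
\]
where $z$ and $z'$ are among the points $\omega_i,\omega_i'$. By \eqref{e:imG} and Proposition~\ref{p:main}(i), each such sum is $O_\prec(N\theta\Psi_0^2)$.

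\step{2}{first derivatives of $\Phi$} With $V$ as in Proposition~\ref{p:main}(iii), the remaining terms are
\begin{equation}\label{e:lin}
N\sum_{i=0}^k\del_i\Phi(X)\,\Im\big(V(\omega_i)-V(\omega_i')\big).
\end{equation}
By that proposition and \eqref{e:lagr}, at these points
\[
V(z)=A_V(m_c)+A_V'(m_c)\,(m(z)-m_c)+O_\prec\big((\theta+\Lambda^2/\varrho^2)\Psi_0^2\big).
\]
The random number $A'_V(m_c)$ is real and does not depend on $E$. Also $\del_EX_i=N\Im(m(\omega'_i)-m(\omega_i))$. So \eqref{e:lin} equals
\[
-A_V'(m_c)\,\frac{\rd}{\rd E}\Phi(X(E))+O_\prec(N\theta\Psi_0^2)
\]
in the window \eqref{e:window}, and it vanishes outside. The first term integrates to zero, since $\Phi(X(E))$ vanishes at both ends of $\mathcal J$.

Altogether, the bracket in \eqref{e:gen} is $O_\prec(N\theta\Psi_0^2)=O_\prec(N^{1/3-\fc+40\fd})$. It has a polynomial deterministic bound, so the same estimate holds for its expectation.
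\end{proof}

\section{Examples}\label{s:ex}

\begin{proof}[Proof of Corollary~\ref{c:ex}]
Part (i) is \eqref{e:gap2} with $q^2=M$. In part (ii), $q^2=(2W+1)^d$. The eigenvalues of $S$ are
\[
\sigma_k=\prod_{i=1}^d\frac{\sin((2W+1)\pi k_i/L)}{(2W+1)\sin(\pi k_i/L)},\qquad k\in\mathbb Z^d\cap(-L/2,L/2]^d.
\]
They satisfy $1-|\sigma_k|\gtrsim\min\{1,(W|k|/L)^2\}$ and $N^{-1}\sum_k\sigma_k^2=q^{-2}$. So we may take $\gamma\asymp(W/L)^2$, and for $d\ge3$,
\[
\fg=\frac1N\sum_{k\ne0}\frac{\sigma_k^2}{1-\sigma_k^2}\lesssim q^{-2}+\frac1N\sum_{0<|k|\le L/W}\frac{L^2}{W^2|k|^2}\lesssim W^{-d}.
\]
Thus \eqref{e:gap} holds once $W$ exceeds both $L^{4/(d+4)}$ and $L^{1-d/6}$ by a fixed power of $L$. The first exponent is the larger one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
Let $n=\lfloor N^{2a}\rfloor\le N^{1/3}$, $n'=N-n$ and $\gamma=N^{-\varepsilon}n^{-1/3}$. Take
\[
H=\begin{pmatrix}H_1&C\\C^{\mathsf T}&H_2\end{pmatrix}
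\]
with independent blocks. Here $C$ is $n\times n'$, with independent Gaussian entries of variance $\gamma/n'$. The blocks $H_1$ and $H_2$ are multiples of GOE matrices whose row sums of variances are $1-\gamma$ and $1-\gamma n/n'$. Then $S$ is stochastic and $q^2\asymp n$. The nontrivial eigenvalues of $S$ are $1-\gamma N/n'$ and numbers of size $O(1/n)$.

Fix $x>0$ and let $E=2+xn^{-2/3}$. By rigidity for the GOE \cite{EYY}, w.o.p.\ the matrix $B=(E-H_2)^{-1}$ is positive definite, with $\Tr B=n'(1+O(n^{-1/3}))$ and $\Tr B^2\lesssim Nn^{1/3}$. By the Schur complement formula, $H$ and $H_1+CBC^{\mathsf T}$ then have the same number of eigenvalues above $E$.

Conditionally on $H_2$, the mean of $CBC^{\mathsf T}$ is $\gamma(1+O(n^{-1/3}))I$. Each of its entries has variance $O(\gamma^2n^{1/3}/N)$. So its deviation from the mean has Hilbert--Schmidt norm of order at most $\gamma n^{7/6}N^{-1/2}\le\gamma n^{-1/3}$ in probability. Thus $CBC^{\mathsf T}=\gamma I+o(n^{-2/3})$ in probability.

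Since $2\sqrt{1-\gamma}+\gamma=2+o(n^{-2/3})$, the variables $n^{2/3}(\lambda_i(H_1)+\gamma-2)$ converge jointly to the $\mathsf a_i$. We have $\bP(\mathsf a_1>0)>0$, and $\mathsf a_1>\mathsf a_2$ almost surely. So there are $0<x<y$ with $\bP(\mathsf a_2<x,\ \mathsf a_1>y)>0$. Applying the above at $x$ and at $y$ shows that $\lambda_1-\lambda_2\ge(y-x)n^{-2/3}$ with probability bounded away from zero. As $n^{-2/3}\gg N^{-2/3}$, the claim follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BvH} A.~S. Bandeira and R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44, 2016.
\bibitem{Bi} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.
\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.
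\bibitem{EKY} L. Erd\H os, A. Knowles and H.-T. Yau. Averaging fluctuations in resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14, 2013.
\bibitem{EKYY2} L. Erd\H os, A. Knowles, H.-T. Yau and J. Yin. Delocalization and diffusion profile for random band matrices. \emph{Comm. Math. Phys.} 323, 2013.
\bibitem{EKYY1} L. Erd\H os, A. Knowles, H.-T. Yau and J. Yin. The local semicircle law for a general class of random matrices. \emph{Electron. J. Probab.} 18, 2013.
\bibitem{EYY} L. Erd\H os, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{HHW} Y. He, J. Huang and C. Wang. Extremal eigenvectors of sparse random matrices. arXiv:2501.16444.
\bibitem{HK} Y. He and A. Knowles. Fluctuations of extreme eigenvalues of sparse Erd\H os--R\'enyi graphs. \emph{Probab. Theory Related Fields} 180, 2021.
\bibitem{HKR} Y. He, A. Knowles and R. Rosenthal. Isotropic self-consistent equations for mean-field random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
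\bibitem{HLY} J. Huang, B. Landon and H.-T. Yau. Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H os--R\'enyi graphs. \emph{Ann. Probab.} 48, 2020.
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
\bibitem{HY} J. Huang and H.-T. Yau. Edge universality of sparse random matrices. arXiv preprint, 2022.
\bibitem{LY} B. Landon and H.-T. Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.
\bibitem{Lee} J. Lee. Higher order fluctuations of extremal eigenvalues of sparse random matrices. arXiv:2108.11634.
\bibitem{LS} J.~O. Lee and K. Schnelli. Local law and Tracy--Widom limit for sparse random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
\bibitem{LZ1} D.-Z. Liu and G. Zou. Edge statistics for random band matrices. arXiv:2401.00492.
\bibitem{LZ2} D.-Z. Liu and G. Zou. Edge universality for inhomogeneous random matrices. arXiv:2508.17838.
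\bibitem{LZ3} D.-Z. Liu and G. Zou. Edge universality for inhomogeneous random matrices II: Markov chain comparison and critical statistics. arXiv:2604.20215.
\bibitem{LP} F. Lust-Piquard. Riesz transforms associated with the number operator on the Walsh system and the fermions. \emph{J. Funct. Anal.} 155, 1998.
\bibitem{So1} S. Sodin. The Tracy--Widom law for some sparse random matrices. \emph{J. Stat. Phys.} 136, 2009.
\bibitem{So2} S. Sodin. The spectral edge of some random band matrices. \emph{Ann. of Math.} 172, 2010.
\bibitem{Sos} A. Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} 207, 1999.
\bibitem{YYY} F. Yang, H.-T. Yau and J. Yin. Delocalization and quantum diffusion of random band matrices in high dimensions I: Self-energy renormalization. arXiv:2104.12048.
\bibitem{YY} F. Yang and J. Yin. Delocalization of random band matrices at the edge. arXiv:2505.11993.
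\end{thebibliography}

\end{document}
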